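# Zeeman's tolerance stability conjecture holds in the C¹ topology exactly in dimensions one and two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeeman's conjecture asserts that, at a generic diffeomorphism, the family of orbit closures varies continuously with the diffeomorphism. We disprove it on every closed manifold of dimension at least three, in every class $C^r$, $1\le r\le\infty$. We prove it for $C^1$ diffeomorphisms of surfaces. The negative result comes from a dimension count. The positive one comes from an asymptotic closing lemma.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold. For a compact metric space $X$, let $\mathcal K(X)$ be the space of its compact subsets, with the Hausdorff distance. Write $\gamma_f(x)$ for the orbit of $x$ and $\gamma_f^+(x)=\{f^k(x):k\ge0\}$. Put
$$\operatorname{Orb}(f)=\text{the closure of }\{\overline{\gamma_f(x)}:x\in M\}\text{ in }\mathcal K(M).$$

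Let $\mathcal D$ be a space of diffeomorphisms. An element $f$ is **tolerance stable in $\mathcal D$** if $\operatorname{Orb}:\mathcal D\to\mathcal K(\mathcal K(M))$ is continuous at $f$. Equivalently, given $\varepsilon>0$ and $g$ close enough to $f$, every orbit closure of either map is $\varepsilon$-close to an orbit closure of the other.

**Conjecture** (Zeeman, formulated by Takens [T1] in 1971). *Tolerance stability is generic in $\mathrm{Diff}^r(M)$.*

### Previous results

- Takens [T1] proved the two weaker versions in which Hausdorff closeness is replaced by just one of its two inclusions.
- White [W] showed that the statement fails if arbitrary spaces of homeomorphisms are allowed. Mazur [M] proved it for the space of all homeomorphisms of $M$.
- Takens [T2] gave a sufficient criterion in terms of pseudo-orbits. Crovisier [C1] proved that, $C^1$-generically, pseudo-orbits are Hausdorff approximated by *finite segments* of orbits.
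- Shadowing [BDT, AD] and orbital shadowing [O] fail on some $C^1$-open sets. These results concern pseudo-orbits, which need not be orbits of $C^1$-close maps.

The conjecture for $\mathrm{Diff}^1(M)$ is recorded as open in [C2, §4.4]. I know of no later solution.

### New results

**Theorem A.** *Tolerance stability is generic in $\mathrm{Diff}^1(M)$ if and only if $\dim M\le2$.*

**Theorem B.** *If $\dim M\ge3$, there is a nonempty open set $\mathcal U\subset\mathrm{Diff}^1(M)$ such that, for every $1\le r\le\infty$, no element of $\mathcal U\cap\mathrm{Diff}^r(M)$ is tolerance stable in $\mathrm{Diff}^r(M)$.*

A diffeomorphism $f$ has a *$\mathcal D$-robust heterodimensional cycle* if it has transitive hyperbolic sets $\Sigma,\Lambda$ of different unstable dimensions whose continuations satisfy
$$W^u(\Sigma_g)\cap W^s(\Lambda_g)\ne\emptyset,\qquad W^u(\Lambda_g)\cap W^s(\Sigma_g)\ne\emptyset$$
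for all $g$ near $f$ in $\mathcal D$.

**Theorem C.** *Let $\mathcal D$ be $\mathrm{Diff}^r(M)$ or $\mathrm{Diff}^r_{\rm vol}(M)$, with $1\le r\le\infty$. The tolerance stable diffeomorphisms are nowhere dense in the open set of diffeomorphisms with a $\mathcal D$-robust heterodimensional cycle.*

**Corollary D.** *If $\dim M\ge3$, then on an open dense subset of $\mathrm{Diff}^1_{\rm vol}(M)$, a diffeomorphism is tolerance stable if and only if it is Anosov.*

The case of surfaces with $r\ge2$ is not decided here.

### The idea

Sumi, Varandas and Yamamoto [SVY], building on [BDT], rule out the specification property as follows. Specification forces an orbit to lie in the unstable manifold of one critical element and in a prescribed piece of the stable manifold of another. When the indices differ, a dimension count shows that some such orbit does not exist.

We use the same obstruction. The difficulty is that the Hausdorff distance forgets time. We restore the order of events by attaching a one-way entrance and a one-way exit to a robust connection between hyperbolic sets.

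On a surface the obstruction disappears, since two curves can cross transversally. What must be proved there is that any orbit can be made heteroclinic without changing its closure much.

## 2. Preliminaries

Hyperbolic sets are compact and invariant, with constant unstable dimension $u(\cdot)$. An invariant compact set is *chain transitive* if any two of its points are joined by arbitrarily fine pseudo-orbits inside it.

We use the standard theory of hyperbolic sets: continuation, invariant manifolds, shadowing and the inclination lemma. One consequence is the following.

**(E)** A chain transitive hyperbolic set can be enlarged, within any neighbourhood, to a chain transitive hyperbolic set containing a periodic orbit.

Indeed, add a nearby periodic orbit and one heteroclinic orbit in each direction.

**Lemma 2.1 (rerouting).** *Let $\Lambda$ be a chain transitive hyperbolic set of $f$, and let $\omega(z)\subset\Lambda$. Let $P$ be a periodic orbit, and let $b$ satisfy $\alpha(b)\subset\Lambda$ and $\omega(b)=P$. Suppose $\hat\Lambda=\Lambda\cup\gamma(b)\cup P$ is hyperbolic. (We allow $b\in P\subset\Lambda$.) Then there are $z_k\in W^s(P)$ with*
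$$z_k\to z,\qquad\overline{\gamma^+(fz_k)}\to\gamma^+(fz)\cup\hat\Lambda.$$

*Proof.* Form a $\delta$-pseudo-orbit that follows $z$ for a long time, travels $\delta$-densely through $\Lambda$, and then follows the orbit of $b$ from far in its past. After a time $n_0$ independent of $\delta$, it stays in a neighbourhood of $\hat\Lambda$ where the shadowing lemma applies. The orbit shadowing this tail eventually stays near $P$, so it lies in $W^s(P)$. Pull it back by $f^{n_0}$ and let $\delta\to0$. ∎

**Gluing.** Suppose $\dim M\ge2$. Let $B$ be a ball around $z$ in a volume-preserving chart. For small vectors $v$ there are smooth volume-preserving diffeomorphisms $h_v$, supported in $B$, which translate a fixed smaller ball by $v$. They satisfy $h_v\to\mathrm{id}$ in $C^\infty$ as $v\to0$. To construct them, integrate a divergence-free cutoff of the constant field $v$.

Let $z^-,z^+$ be close to $z$, and suppose $g^{-j}(z^-),g^j(z^+)\notin B$ for all $j\ge1$. Then the orbit of $z^-$ under $g\circ h_{z^+-z^-}$ consists of the past of $z^-$ and the future of $z^+$. We call this *gluing at $z$*.

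Suppose also that $z^-\in W^u(Q)$ and $z^+\in W^s(P)$ for hyperbolic periodic orbits $Q,P$, and that the dimensions of these manifolds sum to at least $\dim M$. Then a further small local rotation makes the intersection transverse.

## 3. Dimension at least three

Let $\mathcal D$ be as in Theorem C.

**Definition.** A diffeomorphism $f\in\mathcal D$ has a *$\mathcal D$-robust index jump* if it has chain transitive hyperbolic sets $\Sigma,\Lambda$, periodic orbits $Q\not\subset\Sigma$ and $P\not\subset\Lambda$, and points $a,b$ such that:

1. $\alpha(a)=Q$, $\omega(a)\subset\Sigma$, $\alpha(b)\subset\Lambda$ and $\omega(b)=P$.
2. The sets $\hat\Sigma=Q\cup\gamma(a)\cup\Sigma$ and $\hat\Lambda=\Lambda\cup\gamma(b)\cup P$ are hyperbolic, and $u(\hat\Sigma)<u(\hat\Lambda)$.
3. For some $n$ and all $g$ near $f$ in $\mathcal D$,
$$K_g:=g^n\big(W^u_{\rm loc}(\Sigma_g)\big)\cap W^s_{\rm loc}(\Lambda_g)\ne\emptyset.$$

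Local invariant manifolds are taken closed and of fixed size, so $K_g$ is compact. By (2), the sets $\hat\Sigma$ and $\hat\Lambda$ are disjoint.

**Proposition 3.1.** *If $f$ has a $\mathcal D$-robust index jump, there are $\varepsilon>0$ and a neighbourhood $\mathcal V$ of $f$ in $\mathcal D$ with the following property. For every $g\in\mathcal V$ there are smooth volume-preserving $h,h'$, arbitrarily $C^\infty$-close to the identity, such that $\operatorname{Orb}(g\circ h)$ and $\operatorname{Orb}(g\circ h')$ are at distance at least $\varepsilon$.*

*Proof.* **Step 1: a set that determines the order of time.** Let
$$Z=\hat\Sigma\cup\bigcup_{k\in\mathbb Z}f^k(K_f)\cup\hat\Lambda.$$
This set is compact, because $f^k(K_f)$ approaches $\Lambda$ or $\Sigma$ uniformly as $k\to\pm\infty$. Split it into four disjoint compact sets:
$$Z_1=Q\cup\{f^ka:k\le0\},\qquad Z_3=\{b\},\qquad Z_4=P\cup\{f^kb:k\ge1\},$$
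and the remainder $Z_2$. Replace $a$ and $b$ by iterates so that $Z_1$ and $Z_4$ lie in small isolating neighbourhoods of $Q$ and $P$. The only transitions between these pieces under $f$ are
$$1\to1,\quad1\to2,\quad2\to2,\quad2\to3,\quad3\to4,\quad4\to4.\tag{3.1}$$

Let $U_i$ be the closed $2\varepsilon$-neighbourhood of $Z_i$. Choose $\varepsilon$ and then an open $\mathcal V$ so small that, for $g\in\mathcal V$:

- The $U_i$ are disjoint, and $g(U_i)$ can meet $U_j$ only for the transitions (3.1).
- A point whose past stays in $U_1$ lies in $W^u(Q_g)$. A point whose future stays in $U_4$ lies in $W^s(P_g)$.
- There is a family $h_v$ as in §2, supported away from $U_1\cup U_2\cup U_4$, which translates $U_3$ by $v$.

Call an orbit *crossing* if it lies in $\bigcup U_i$ and meets both $U_1$ and $U_4$. By (3.1), its itinerary must be
$$\ldots1,1,2,\ldots,2,3,4,4,\ldots$$

**Step 2: the dimension count.** Fix $g\in\mathcal V$ and a small $v$. Suppose $g\circ h_v$ has a crossing orbit, and let $w$ be its unique point in $U_3$. The maps $g\circ h_v$ and $g$ agree on the other $U_i$. Hence
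$$w\in W^u(Q_g),\qquad w+v\in W^s(P_g).$$
So, in the chart, $v$ belongs to the difference set $W^s(P_g)-W^u(Q_g)$. This set is a countable union of $C^1$ images of discs of dimension
$$\dim M-u(\hat\Lambda)+u(\hat\Sigma)<\dim M,$$
and therefore has measure zero. Thus there are arbitrarily small $v$ for which $g\circ h_v$ has no crossing orbit. Put $h'=h_v$.

**Step 3: creating a crossing orbit.** The set $K_g$ depends upper semicontinuously on $g$, and its iterates approach $\Sigma_g$ and $\Lambda_g$ uniformly. Shrink $\mathcal V$ so that, for $g\in\mathcal V$ and $z\in K_g$, the set
$$Z'=\hat\Sigma_g\cup\gamma_g(z)\cup\hat\Lambda_g$$
lies within $\varepsilon/2$ of $Z$ and comes within $\varepsilon/2$ of both $Q$ and $P$.

Choose such a $z$. Lemma 2.1, applied to $g$ and $g^{-1}$, gives points $z_k^+\in W^s(P_g)$ and $z_k^-\in W^u(Q_g)$ converging to $z$. The point $z$ is isolated in $Z'$ and is not periodic. So the strict future of $z_k^+$ and the strict past of $z_k^-$ avoid a fixed ball around $z$.

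Glue at $z$. We get $h$ arbitrarily close to the identity such that $g\circ h$ has an orbit closure $A$ within $\varepsilon/2$ of $Z'$. Any orbit whose closure is at distance less than $\varepsilon$ from $A$ is crossing. By Step 2, $A$ is at distance at least $\varepsilon$ from every element of $\operatorname{Orb}(g\circ h')$. ∎

**Proposition 3.2.** *A diffeomorphism with a $\mathcal D$-robust heterodimensional cycle is a limit in $\mathcal D$ of diffeomorphisms with a $\mathcal D$-robust index jump.*

*Proof.* Label the sets of the cycle so that $u(\Sigma)<u(\Lambda)$. By (E), enlarge them to chain transitive hyperbolic sets containing periodic orbits $Q_0\subset\Sigma$ and $P_0\subset\Lambda$. The robust intersections remain. Take
$$z\in W^u(\Sigma)\cap W^s(\Lambda),\qquad z'\in W^u(\Lambda)\cap W^s(\Sigma).$$
Both points are isolated in $\Sigma\cup\Lambda\cup\gamma(z)\cup\gamma(z')$.

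Apply Lemma 2.1 and glue at $z'$ and at $z$. After this small perturbation we may assume that $z\in W^u(Q_0)\cap W^s(P_0)$ and $z'\in W^u(P_0)\cap W^s(Q_0)$. We may also assume that the second intersection is transverse, since the dimensions there sum to more than $\dim M$.

By the inclination lemma, $z$ is a limit of points of $W^u(P_0)$ whose strict pasts stay arbitrarily close to the compact set
$$P_0\cup\gamma(z')\cup Q_0\cup\{f^{-k}z:k\ge1\}.$$
This set does not contain $z$. Gluing at $z$ therefore creates a transverse homoclinic point of $P_0$ outside $\Lambda$.

By the Birkhoff–Smale theorem, there is a periodic orbit $P\not\subset\Lambda$ homoclinically related to $P_0$. Let $b$ be a transverse intersection point of $W^u(P_0)$ and $W^s(P)$. Then $\Lambda\cup\gamma(b)\cup P$ is hyperbolic.

This configuration persists under perturbation, and so does the robust cycle. Repeating the argument for the inverse map gives $Q$ and $a$. Thus (1) and (2) hold on a small open subset of $\mathcal D$, as close as we like to the original map.

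That open set is covered by the relatively closed sets
$$\{g:g^n(W^u_{\rm loc}(\Sigma_g))\cap W^s_{\rm loc}(\Lambda_g)\ne\emptyset\},\qquad n\ge1.$$
By Baire's theorem one of them has nonempty interior. This gives (3). ∎

**Proof of Theorem C.** By Proposition 3.1, no element of $\mathcal V$ is tolerance stable. By Proposition 3.2, the union of such open sets is dense among the diffeomorphisms with a robust cycle. ∎

**Proof of Theorem B.** Bonatti and Díaz [BD] proved that a diffeomorphism with a heteroclinic cycle between two saddles whose unstable dimensions differ by one is a $C^1$-limit of diffeomorphisms with $C^1$-robust heterodimensional cycles. Such a cycle of saddles can be placed in a ball of any manifold of dimension at least three.

Apply Propositions 3.2 and 3.1 with $\mathcal D=\mathrm{Diff}^1(M)$, and put $\mathcal U=\mathcal V$. If $g\in\mathcal U$ is $C^r$, then $g\circ h$ and $g\circ h'$ are arbitrarily $C^r$-close to $g$. So $g$ is not tolerance stable in $\mathrm{Diff}^r(M)$. ∎

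**Proof of Corollary D.** In dimension at least three, every element of $\mathrm{Diff}^1_{\rm vol}(M)$ is approximated by Anosov diffeomorphisms or by diffeomorphisms with a robust heterodimensional cycle [C2, §0.3.a]. An Anosov diffeomorphism is conjugate to each nearby map by a homeomorphism close to the identity, so it is tolerance stable. Theorem C handles the other case. ∎

## 4. Surfaces: reduction to a closing lemma

On the circle, Morse–Smale diffeomorphisms are open and dense. They are tolerance stable for the same reason as Anosov diffeomorphisms. So it remains to prove Theorem A when $\dim M=2$, which we assume from now on. All neighbourhoods of diffeomorphisms are now $C^1$-neighbourhoods.

Consider the transverse intersection points of stable and unstable manifolds of hyperbolic periodic orbits of $g$, including the periodic points themselves. Let $\operatorname{Het}(g)\subset\operatorname{Orb}(g)$ be the closure of the set of their orbit closures.

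For a hyperbolic periodic orbit $O$ in an open set $U$, define:

- $W^s_U(O)$, the points of $W^s(O)$ whose forward orbit lies in $U$;
- $W^u_U(O)$, the analogous set for the inverse map;
- $H_U(O)$, the transverse homoclinic points of $O$ whose orbit lies in $U$.

The set $\operatorname{Het}$ and the closures of these three sets vary lower semicontinuously with the map. A semicontinuous compact-valued map is continuous on a residual set. Hence there is a residual set $\mathcal G\subset\mathrm{Diff}^1(M)$ whose elements $f$ have the following properties.

- **(G1)** All periodic orbits are hyperbolic (Kupka–Smale).
- **(G2)** Every chain transitive set is a Hausdorff limit of periodic orbits. For each $\delta>0$, every sufficiently fine finite pseudo-orbit is within Hausdorff distance $\delta$ of a finite orbit segment (Crovisier [C1]).
- **(G3)** Every chain transitive set with a dominated splitting is hyperbolic (Pujals–Sambarino [PS], in the generic form of [ABCD]).
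- **(G4)** The map $f$ is a continuity point of $\operatorname{Het}$. It is also a continuity point of the closures of $W^s_U(O)$, $W^u_U(O)$ and $H_U(O)$, for every $O$ and every $U\supset O$ that is a finite union of sets from a fixed countable base.

**Proposition 4.1 (asymptotic closing).** *Let $f\in\mathcal G$. Suppose that*
$$g_n\to f,\qquad y_n\to y,\qquad Y_n:=\overline{\gamma^+_{g_n}(y_n)}\to Y,\qquad y\notin f(Y).$$
*Let $\varepsilon>0$ and let $\mathcal U$ be a neighbourhood of $f$. Then there are $g\in\mathcal U$, a hyperbolic periodic orbit $O$ of $g$, and $y'\in W^s(O)\setminus O$ such that $d(y,y')<\varepsilon$ and $\overline{\gamma_g^+(y')}$ is $\varepsilon$-close to $Y$.*

**Proof of Theorem A, assuming Proposition 4.1.** Let $f\in\mathcal G$ and $g_n\to f$. Let $Z$ be a limit of closures of $g_n$-orbits. We claim that $Z\in\operatorname{Het}(f)$.

The claim gives
$$\limsup\operatorname{Orb}(g_n)\subset\operatorname{Het}(f)\subset\liminf\operatorname{Het}(g_n)\subset\liminf\operatorname{Orb}(g_n).$$
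For the constant sequence it gives $\operatorname{Orb}(f)=\operatorname{Het}(f)$. Hence it implies that $f$ is tolerance stable.

Write $v\dashv v'$ if there are arbitrarily fine pseudo-orbits in $Z$ from $v$ to $v'$. Any two distinct points of $Z$ are comparable, since $Z$ is a limit of single orbits. If every point is chain recurrent in $Z$, the relation $\dashv$ is symmetric. Then $Z$ is chain transitive, and (G2) proves the claim.

Otherwise, take $z\in Z$ that is not chain recurrent in $Z$, and points $z_n\to z$ on the given orbits. Along a subsequence, the closures of the strict future and the strict past of $z_n$ converge to sets $Z^+$ and $Z^-$. We have $z\dashv v$ for $v\in Z^+$, and $v\dashv z$ for $v\in Z^-$. Therefore
$$Z=Z^-\sqcup\{z\}\sqcup Z^+.$$

Apply Proposition 4.1 to $f$ with $(y,Y)=(fz,Z^+)$, and to $f^{-1}$ with $(y,Y)=(f^{-1}z,Z^-)$. We obtain diffeomorphisms $g^\pm$ arbitrarily close to $f$, and points $y^\pm$ arbitrarily close to $f^{\pm1}z$. Their half-orbits approximate $Z^\pm$ and converge to hyperbolic periodic orbits.

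Using fixed cutoff functions, combine $g^+$ and $g^-$ into one map $g$, equal to $g^\pm$ on disjoint fixed neighbourhoods of $Z^\pm$. It tends to $f$ as $g^\pm\to f$. Now glue the past of $g(y^-)$ to the future of $g^{-1}(y^+)$ at $z$.

Both invariant manifolds involved have dimension at least one. Since $\dim M=2$, their intersection can be made transverse. So maps arbitrarily close to $f$ have elements of $\operatorname{Het}$ arbitrarily close to $Z$. By (G4), $Z\in\operatorname{Het}(f)$. ∎

We turn to Proposition 4.1. Along a subsequence, the sets $L_n=\omega_{g_n}(y_n)$ converge to a chain transitive set $L\subset Y$. There are two cases, according to whether $L$ contains a nonempty hyperbolic set.

## 5. The case where $L$ contains a hyperbolic set

We use Hayashi's connecting lemma [H], in the localized form stated in [C1].

**Connecting lemma.** *Let $w$ be a nonperiodic point of $f$, and let $\mathcal U$ be a neighbourhood of $f$. There is $m$ such that every neighbourhood $B$ of $w$ contains a neighbourhood $B'$ with the following property. Put $\Delta=\bigcup_{k=0}^mf^k(B)$. Suppose $p,q\notin\Delta$ and $f^i(p),f^{-j}(q)\in B'$ for some $i,j\ge1$. Then some $g\in\mathcal U$, equal to $f$ outside $\Delta$, has an orbit segment from $p$ to $q$ contained in*
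$$\Delta\cup\{p,\ldots,f^ip\}\cup\{f^{-j}q,\ldots,q\}.$$

The next lemma is a standard consequence. We include the proof.

**Lemma 5.1.** *Let $f\in\mathcal G$, and let $K$ be a chain transitive set properly containing a periodic orbit $O$. Then $K\subset\overline{H_U(O)}$ for every open $U\supset K$.*

*Proof.* We may take $U$ as in (G4). By chain transitivity, $K$ contains a point of $W^s(O')\setminus O'$ for each periodic orbit $O'\subset K$. So nonperiodic points are dense in $K$. Let $v$ be one of them.

Choose $w\in K\cap W^s(O)\setminus O$ whose forward orbit misses $v$. By (G2), there are periodic orbits in $U$ passing arbitrarily close to both $v$ and $w$. Apply the connecting lemma at $w$, with $p$ near $v$ on such an orbit and $q=f^{m+1}(w)$. For small $B$, it puts $p$ in $W^s_U(O)$ for the perturbed map. By (G4), $v\in\overline{W^s_U(O)}$. Symmetrically, $v\in\overline{W^u_U(O)}$.

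Now apply the connecting lemma at $v$, with $p\in W^u(O)$ and $q\in W^s(O)$ close to $O$. It creates a homoclinic orbit in $U$ whose first point in $\Delta$ lies in $B$. Make this orbit transverse and apply (G4). ∎

**Proof of Proposition 4.1 in this case.** Let $K$ be the set of points reachable from $L$ by arbitrarily fine pseudo-orbits in $Y$. Every point of $Y$ reaches $L$ in this way. So $K$ is a chain class of $f|_Y$, and is therefore compact, invariant and chain transitive. In particular $y\notin K$.

If $K$ is a periodic orbit, then $L_n$ is its continuation for large $n$. We take $g=g_n$ and $y'=y_n$.

Otherwise $K$ contains a nonperiodic point $w$. Let $U$ be the $\varepsilon$-neighbourhood of $K$, with $\varepsilon$ so small that $y\notin\overline U$. Apply (E) to a minimal hyperbolic subset of $L$. This enlarges $K$, inside $U$, to a chain transitive set properly containing a periodic orbit $O$.

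By Lemma 5.1, $K\subset\overline{H_U(O)}$. So $O$ and finitely many of its transverse homoclinic orbits form a chain transitive hyperbolic set $\Lambda\subset U$ that comes within $\varepsilon$ of every point of $K$. Shrink $\mathcal U$ so that the continuations $\Lambda_g$ have the same properties.

There are a neighbourhood $W\subset U$ of $K$ and $\delta>0$ such that:

> An $f$-orbit segment in the $\delta$-neighbourhood of $Y$ stays in $U$ after it has entered $W$.

Otherwise a limit of such segments would give arbitrarily fine pseudo-orbits in $Y$ from $K$ to a point outside $U$.

Apply the connecting lemma at $w$. Choose $B$ so that $\Delta\subset W$ and $\overline\Delta\cap O=\emptyset$. Since $w\in\overline{H_U(O)}$, there is $q\in W^s(O)$ whose orbit lies in $U$, whose past meets $B'$, and whose forward orbit misses $\Delta$.

Apply (G2) to long initial segments of the orbits of $y_n$. We get an $f$-orbit segment $S$ arbitrarily close to $Y$, which we may assume meets $B'$. Since $y\notin f(Y)$, a point of $S$ close to $y$ must be its first point $p$.

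The connecting lemma gives $g\in\mathcal U$ with $p\in W^s(O)$. The new orbit follows $S$ until it enters $W$, and the rest of $S$ lies in $U$. Hence
$$S\setminus U\subset\gamma_g^+(p)\subset S\cup U.$$
Finally, Lemma 2.1 gives $y'\in W^s(O)$ near $p$ whose forward orbit approximates $\gamma_g^+(p)\cup\Lambda_g$. This set is within $4\varepsilon$ of $Y$. As $\varepsilon$ is arbitrary, the proposition follows. ∎

## 6. The case where $L$ contains no hyperbolic set

By (G1), $L$ has no periodic point. By (G3), applied to minimal subsets, no nonempty compact invariant subset of $L$ has a dominated splitting.

We first close a loop so that the incoming orbit passes much closer to one point of the loop than to any other. We then change the derivative along the loop so that it captures the incoming orbit.

Write $\mathfrak m(A)=\|A^{-1}\|^{-1}$. Shrink $\mathcal U$ so that $\|Dg^{\pm1}\|\le C_0$ for all $g\in\mathcal U$.

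### 6.1. Control of tangent vectors

The first lemma is the construction behind Franks' lemma, with prescribed radii.

**Lemma 6.1.** *There are $\alpha\in(0,1/8)$, $\rho>0$ and a neighbourhood $\mathcal U_1\subset\mathcal U$ of $f$ with the following property. Let $g\in\mathcal U_1$, and let $B(o_k,2r_k)$ be finitely many disjoint balls with $0<r_k<\rho$. Let $S_k$ be linear maps of $T_{o_k}M$ with $\|S_k-I\|\le4\alpha$. Then some $g'\in\mathcal U$ equals $g$ outside these balls and satisfies*
$$g'(\exp_{o_k}v)=\exp_{g(o_k)}\big(Dg(o_k)S_kv\big)\qquad\text{for }|v|\le r_k.$$

*Proof.* In exponential charts, interpolate between $g$ and the linear map using a fixed bump function rescaled by $r_k$. The change in the derivative is at most a constant times the sum of $\alpha$ and the oscillation of $Dg$ on the ball. This oscillation is uniformly small when $\rho$ and $\mathcal U_1$ are small. ∎

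The next lemma uses the absence of domination to turn vectors, an idea of Mañé and Bochi [B].

**Lemma 6.2.** *There are $N\ge1$, a neighbourhood $V$ of $L$ and a neighbourhood $\mathcal U_2\subset\mathcal U_1$ of $f$ with the following property. Put $\mu(o)=\mathfrak m(Df^N(o))$. Let $g\in\mathcal U_2$, $o\in V$ and $0\ne v_0\in T_oM$, and let $\ell$ be a line in $T_{g^No}M$. Then there are linear maps $S_k$ with $\|S_k-I\|\le3\alpha$ such that the vectors $v_{k+1}=Dg(g^ko)S_kv_k$ satisfy*
$$v_N\in\ell,\qquad|v_N|\le\tfrac1{10}\mu(o)|v_0|.$$

*Proof.* We first find $N_0$ such that, along any orbit segment of length $N_0$ in $L$, any line can be sent to any line by inserting rotations of angle at most $\alpha$.

Give each projective line the angle metric, of total length $\pi$. Write $I^\alpha$ for the closed $\alpha$-neighbourhood of an arc $I$. The sets of reachable lines satisfy $I_{k+1}=Df(I_k^\alpha)$. They are arcs until they become the whole projective line.

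If no $N_0$ exists, take a limit from the middles of longer and longer segments. This gives a full orbit in $L$, with arcs $I_k$ of length at most $\pi-2\alpha$ satisfying $Df(I_k^\alpha)\subset I_{k+1}$. The arcs $I_k^{\alpha/2}$ have length between $\alpha$ and $\pi-\alpha$. Each is mapped into the next, at distance at least $\alpha/2$ from its boundary. By the cone criterion, this orbit and its closure have a dominated splitting, a contradiction.

Now let $g=f$, $o\in L$ and $N=2N_0+N_1$. Proceed in three stages:

1. Use $N_0$ steps to turn the vector to a direction most contracted by the next $N_1$ iterates.
2. During these $N_1$ iterates, take $S_k=(1-\alpha)I$.
3. Use the last $N_0$ steps to turn the vector into $\ell$.

Then
$$|v_N|\le C_0^{4N_0}(1-\alpha)^{N_1}\mu(o)|v_0|.$$
Choose $N_1$ so that $C_0^{4N_0}(1-\alpha)^{N_1}\le1/20$.

For $g$ near $f$ and $o$ near $L$, identify nearby tangent spaces isometrically and use the maps $S_k$ of a nearby point of $L$. The final vector changes by a uniformly small relative amount. A small change of $S_{N-1}$ corrects its direction. ∎

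**Lemma 6.3.** *After shrinking $V$ and $\mathcal U_2$, there is $C\ge1$ such that every orbit in $V$ of every $g\in\mathcal U_2$ satisfies*
$$\prod_{i=0}^{j-1}\mu(g^{iN}o)\le C\,2^j\qquad\text{for all }j\ge0.$$

*Proof.* By continuity, it suffices to find one $j$ such that $\prod_{i<j}\mu(f^{iN}o)<2^j$ for all $o\in L$.

Suppose there is none. Taking a limit of empirical measures and then an ergodic component, we get an ergodic $f^N$-invariant measure on $L$ with $\int\log\mu\ge\log2$. For a typical point $o$, the products $\prod_{i<j}\|Df^{-N}(f^{-iN}o)\|$ decay exponentially. Hence the Lipschitz constant of $f^{-jN}$ on a small fixed ball around $o$ tends to zero.

By recurrence, some $f^{-jN}$ is a contraction of this ball into itself. Its fixed point is a limit of iterates of $o$, so it is a periodic point in $L$. This is a contradiction. ∎

### 6.2. Closing a loop with an isolated point of approach

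We need a planar version of Pugh's linear algebra lemma [P].

**Lemma 6.4.** *Let $T_k:E\to E_k$, $k\ge0$, be isomorphisms of Euclidean planes, and let $\eta>0$. There are a norm $\|\cdot\|_*$ on $E$ and an integer $J$ with the following property. Put $\kappa_k=\min_{\|v\|_*=1}|T_kv|$. Any $a,b\in E$ are joined by points $c_0=a,\ldots,c_J=b$ with*
$$|T_k(c_{k+1}-c_k)|\le\eta\kappa_k\|a-b\|_*,\qquad\min\big(\|c_k-a\|_*,\|c_k-b\|_*\big)\le\tfrac34\|a-b\|_*.$$

*Proof.* Suppose first that $\|T_k\|/\mathfrak m(T_k)$ is bounded along a subsequence. Keep the Euclidean norm, and move along the segment $[a,b]$ in small equal steps at sufficiently many times of that subsequence. Stay still at all other times.

Otherwise the ratio tends to infinity. Along a subsequence, the most contracted unit vectors of $T_k$ converge to a vector $e_1$. Complete it to an orthonormal basis $e_1,e_2$, and set
$$\|\xi_1e_1+\xi_2e_2\|_*^2=\lambda^2\xi_1^2+\xi_2^2.$$
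Let $u_k$ be a $\|\cdot\|_*$-unit vector realizing $\kappa_k$. With suitable choices of sign:

- For fixed $k$, we have $\|u_k-e_2\|_*\to0$ as $\lambda\to0$. Indeed, $|T_ku_k|\le|T_ke_2|$ bounds the coordinate $\xi_1$ of $u_k$.
- For fixed $\lambda$, we have $u_k\to e_1/\lambda$ along the subsequence. Indeed, $|T_ku_k|=O(\mathfrak m(T_k))$, so the component of $u_k$ along the most expanded direction tends to zero.

Fix an integer $\nu>2/\eta$. Choose $\lambda$ so that $u_0,\ldots,u_{\nu-1}$ are very close to $e_2$. Then choose $\nu$ later times at which $u_k$ is very close to $e_1/\lambda$. The averages $u$ and $u'$ of these two groups form an almost orthonormal basis for $\|\cdot\|_*$. So $b-a=su+s'u'$ with $|s|,|s'|\le2\|a-b\|_*$.

Move by $su_k/\nu$ at the times of the first group, and by $s'u_k/\nu$ at those of the second. This gives the first inequality. The path is as close as we wish, relative to $\|a-b\|_*$, to the two legs of a right triangle with hypotenuse $[a,b]$. Every point of those legs is within $\|a-b\|_*/\sqrt2$ of $a$ or $b$. This gives the second inequality. ∎

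Since $y\notin f(Y)$ and $L$ is invariant, the orbit of $y$ misses $L$. For large $n$ we thus have $y_n\notin L_n$. Hence the points
$$x_k:=g_n^k(y_n),\qquad k\ge0,$$
are distinct and lie outside $L_n$.

**Lemma 6.5.** *Let $\theta\in(0,1)$, and let $\mathcal U'$ be a neighbourhood of $f$. The following holds for all large $n$. For every $T$ and every $\beta>0$ there are $g\in\mathcal U'$, a periodic orbit $O$ of $g$, a point $o\in O$ and $t\ge T$ such that:*

1. *$x_0,\ldots,x_t$ is a segment of a $g$-orbit, and $x_t\ne o$;*
2. *$O$ lies in the $\beta$-neighbourhood of $L_n$;*
3. *with $X=O\cup\{x_0,\ldots,x_{t-1}\}$,*
$$d(x_t,o)\le\min\big(\beta,\ \theta\,d(o,X\setminus\{o\})\big).$$

*Proof.* Fix $p\in L$, and identify a neighbourhood of $p$ with a neighbourhood of $0$ in $E=T_pM$. Apply Lemma 6.4 to $T_k=Df^k(p)$, with $\eta$ small in terms of $\theta$ and $\mathcal U'$.

There is a small open ball $B$ around $p$ such that, for large $n$, the sets $g_n^k(B)$, $0\le k\le J$, are disjoint, and
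$$\tfrac12|T_k(c-c')|\le d(g_n^kc,g_n^kc')\le2|T_k(c-c')|\qquad(c,c'\in B,\ 0\le k\le J).\tag{6.1}$$
Fix such an $n$, large enough that there is a point $p_n\in L_n\cap B$.

*Choice of two returns.* Take two points of the forward orbit very close to $p_n$. Let $F$ be the intersection of $B$ with a finite initial orbit segment containing both. Suppose a third point of $F$ is within $0.9$ times their $\|\cdot\|_*$-distance of one of them. Then replace the pair by that closer pair, and repeat.

The process stops because $F$ is finite. The total displacement is at most nine times the initial distance. We obtain $x_i,x_j$ with $i<j$ and $\delta=\|x_i-x_j\|_*$, such that no other point of $F$ is within $0.9\delta$ of either.

These two points can be taken arbitrarily close to $p_n$. Since $p_n$ is not on the orbit, $i$ is then arbitrarily large. Also $j-i>J$, because the sets $g_n^k(B)$ are disjoint.

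*Isolation.* Let $c_0=x_j,\ldots,c_J=x_i$ be the path from Lemma 6.4. Put
$$b_k=g_n^k(c_k),\qquad R_k=\kappa_k\delta/20,\qquad D_k=B(b_k,R_k).$$
If the pair is close enough to $p_n$, then $D_k\subset g_n^k(B)$, and $D_k$ misses $x_0,\ldots,x_J$. In particular the $D_k$ are disjoint.

By (6.1), $g_n^{-k}(D_k)$ lies within $\delta/10$ of $c_k$. So each of its points is within $0.85\delta$ of $x_i$ or $x_j$. By the choice of the pair,
$$x_l\in D_k\ \text{ and }\ l<j\quad\Longrightarrow\quad l=i+k.\tag{6.2}$$

*Closing.* For $k<J$ we have $d(b_k,g_n^kc_{k+1})\le40\eta R_k$. So there is a diffeomorphism $h$, supported in the balls $D_k'=B(b_k,\theta R_k)$ with $k<J$, such that $h(b_k)=g_n^k(c_{k+1})$. Its $C^1$-distance from the identity is $O(\eta/\theta)$. Thus $g=g_n\circ h$ lies in $\mathcal U'$, by the choice of $\eta$ and for $n$ large.

We have $g(b_k)=b_{k+1}$, $b_0=x_j$ and $b_J=x_{i+J}$. By (6.2),
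$$O=\{b_0,\ldots,b_{J-1},x_{i+J},\ldots,x_{j-1}\}$$
is a periodic orbit of $g$.

Some $k<J$ satisfies $x_{i+k}\in D_k'$. Otherwise (6.2) would give $g^J(x_i)=x_{i+J}=g^J(x_j)$, contradicting injectivity. Take the least such $k$, and put $t=i+k$ and $o=b_k$.

By (6.2), the segment $x_0,\ldots,x_t$ is unchanged and $X\cap D_k=\{o\}$. Also $x_t=g^k(x_i)\ne g^k(x_j)=o$, and $d(x_t,o)<\theta R_k$. The requirements involving $T$ and $\beta$ hold when the pair is close enough to $p_n$. ∎

### 6.3. Capture

We now finish the proof of Proposition 4.1.

**Constants.** Choose $q_0\ge1$ with $C_0^NC\,5^{-q_0}<1$. Shrink $V$ and $\mathcal U_2$, and choose $\sigma<\min(\rho,\varepsilon/4)$, so that the following hold for $g\in\mathcal U_2$ and large $n$.

- Every periodic orbit of $g$ in $V$ has period at least $q_0N$. This is possible because $L$ has no periodic point.
- The points $x_0,\ldots,x_N$ are at distance more than $\sigma$ from $V$. This is possible because $x_k\to f^k(y)\notin L$ as $n\to\infty$.
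- If $d(w,g^No)<\sigma$, then
$$d(g^{-N}w,o)\le2\,d(w,g^No)/\mu(o).\tag{6.3}$$

Put $\theta=(2C_0^2)^{-N}/10$. Fix $n$ large enough for Lemma 6.5 with $\mathcal U'=\mathcal U_2$. Require also that $L_n$ lies in the interior of $V$, that $d(y_n,y)<\varepsilon$, and that $Y_n$ is $\varepsilon/4$-close to $Y$.

Choose $T$ so that $x_0,\ldots,x_T$ is $\varepsilon/4$-dense in $Y_n$. Choose $\beta<\theta\sigma/C$ so that the $\beta$-neighbourhood of $L_n$ lies in $V$. Lemma 6.5 gives $g,O,o,t$ and $X$. Write $o_k=g^k(o)$, and write the period of $O$ as $\tau=qN+e$, with $q\ge q_0$ and $0\le e<N$.

**The room available around the loop.** Put
$$s_k=\min\big(\sigma,\ d(o_k,X\setminus\{o_k\})\big).$$
A point of $X$ within $\sigma$ of $O$ is not among $x_0,\ldots,x_N$. So its first $N$ preimages also lie in $X$. Pulling such a point back and using (6.3), we obtain
$$s_{k+1}\ge s_k/C_0,\qquad s_{k+N}\ge\min\big(\sigma,\ \tfrac12\mu(o_k)s_k\big).\tag{6.4}$$

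**The room needed.** Let $v_0=\exp_o^{-1}(x_t)$. Apply Lemma 6.2 to the $q$ successive blocks of length $N$, and take $S_k=I$ for the last $e$ steps. In the last full block, choose the target line to be the preimage of $\mathbb Rv_0$ under $Dg^e$. This gives vectors $v_{k+1}=Dg(o_k)S_kv_k$ with
$$v_\tau=c\,v_0\quad\text{for some real }c.$$

Put $r_k=|v_k|$. Lemmas 6.2 and 6.3 give
$$r_{(j+1)N}\le\tfrac1{10}\mu(o_{jN})r_{jN}\quad(j<q),\qquad r_{jN}\le C\,5^{-j}r_0\le\theta\sigma\quad(j\le q).\tag{6.5}$$
In particular $|c|\le C_0^NC\,5^{-q}<1$.

By Lemma 6.5, $r_0\le\theta s_0$. Comparing (6.4) with (6.5), induction gives $r_{jN}\le\theta s_{jN}$ for all $j\le q$. In one step, the ratio $r_k/s_k$ grows by a factor of at most $2C_0^2$. By the choice of $\theta$,
$$r_k\le s_k/10\qquad(0\le k<\tau).$$
Hence the balls $B(o_k,2r_k)$, $0\le k<\tau$, are pairwise disjoint and miss $x_0,\ldots,x_{t-1}$.

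**The perturbation.** The product of the maps $Dg(o_k)S_k$ around $O$ has eigenvalue $c$. Change $S_0$ slightly, keeping $S_0v_0$ fixed, so that the other eigenvalue does not have modulus one. Lemma 6.1 then gives $g'\in\mathcal U$ for which $O$ is a hyperbolic periodic orbit.

The $g'$-orbit of $y_n=x_0$ follows $x_0,\ldots,x_t$. Since $|c|<1$, it then stays in the regions where $g'$ is linear:
$$(g')^{l\tau+k}(x_t)=\exp_{o_k}(c^lv_k)\qquad(l\ge0,\ 0\le k<\tau).$$
So $y_n\in W^s(O)\setminus O$.

Its forward orbit contains $x_0,\ldots,x_T$ and lies within $\beta+\sigma<\varepsilon/2$ of $Y_n$. Its closure is therefore $\varepsilon$-close to $Y$. This proves Proposition 4.1 and completes the proof of Theorem A. ∎
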